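\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Boundary Harnack with H\"older estimates in open sets]
{H\"older estimates in the nonlocal boundary Harnack principle for arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a nonlocal elliptic operator of order $2s$ in non-divergence form, and let $u$ and $v\geq0$ be solutions in $\Omega\cap B_1$ that vanish in $B_1\setminus\Omega$.
We show that $u/v$ is H\"older continuous up to the boundary in \emph{every} open set $\Omega$, with exponent and norm independent of $\Omega$, provided that the kernel $K(x,y)$ is H\"older in $x$ and a mild condition on long jumps holds.
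The kernel may be merely measurable in $y$.
The exponent is $c(1-s)$ and the norm is at most $C/(1-s)$, and both orders are optimal as $s\to1$.

For bounded measurable coefficients we bound the oscillation of $u/v$ in any open set by means of a Wiener-type integral.
When the complement of $\Omega$ has positive density, the divergence of this integral is necessary and sufficient for all such quotients to be continuous.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper is about the boundary regularity of the quotient of two solutions of a nonlocal equation, in open sets with no regularity at all.
The operators we study are
\begin{equation}\label{L}
Lu(x)=\int_{\R^n}\left(\frac{u(x+y)+u(x-y)}{2}-u(x)\right)K(x,y)\,dy,
\end{equation}
where $K$ is a Borel function such that
\begin{equation}\label{ellipt}
K(x,y)=K(x,-y),\qquad 0<\frac{\lambda}{|y|^{n+2s}}\leq K(x,y)\leq \frac{\Lambda}{|y|^{n+2s}}.
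\end{equation}

A boundary Harnack principle has two parts: the quotient is bounded, and it is H\"older continuous.
The first part is now well understood.
For the fractional Laplacian it is due to Bogdan \cite{Bog} in Lipschitz domains, and to Song-Wu \cite{SW} and Bogdan-Kulczycki-Kwa\'snicki \cite{BKK08} in open sets; see \cite{BKK15} for jump processes in duality.
Ros-Oton and Serra \cite{RS} proved it for the class \eqref{L}-\eqref{ellipt} in every open set, with a constant that depends on the size of a ball contained in the set.
Cao and Chen \cite{CC} then obtained a constant independent of the set, for nonnegative harmonic functions of a large family of Hunt processes, including non-divergence form ones with measurable coefficients.

Less is known about the second part.
H\"older continuity of the quotient is proved in \cite{Bog,RS} for Lipschitz domains, and more general kernels are treated in smoother domains in \cite{GR}.
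In arbitrary open sets, the existence of boundary limits of the quotient was shown in \cite{BKK08} for the fractional Laplacian, uniformly in the set.
It was extended by Juszczyszyn-Kwa\'snicki \cite{JK} and Kim-Song-Vondra\v{c}ek \cite{KSV1,KSV2} to processes in duality, under a continuity assumption on the jump kernel at the so-called inaccessible points.
These results are stated without a rate of convergence.
For $\sqrt{-\Delta}$ one can get a rate by passing to the harmonic extension and using the boundary Harnack principle in slit domains \cite{DS,RT}, but this tool is not available for general kernels.

Our main result is a H\"older estimate that holds in all open sets.
We write
\[T_r(w;x_0)=\int_{\R^n}\frac{|w(z)|}{(r+|z-x_0|)^{n+2s}}\,dz,\qquad T_r(w)=T_r(w;0),\qquad \|w\|=T_1(w),\]
and we normalize the two solutions by
\begin{equation}\label{norm}
v\geq0\quad\textrm{in }\R^n,\qquad \|v\|=1,\qquad \|u\|\leq1.
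\end{equation}
In particular, $u$ may change sign.

\begin{thm}\label{thm-holder}
Let $0<s_0\leq s<1$, $\beta\in(0,1]$, $A\geq1$, and let $L$ be as in \eqref{L}-\eqref{ellipt}, with
\begin{equation}\label{Kx}
|K(x,y)-K(x',y)|\leq \frac{A|x-x'|^\beta}{|y|^{n+2s}}\qquad\textrm{for }x,x'\in B_1.
\end{equation}
Let $\Omega\subset\R^n$ be an arbitrary open set, and let $u,v\in C(B_1)$ satisfy \eqref{norm} and
\begin{equation}\label{pb}
\left\{\begin{array}{ll}
Lu=f,\quad Lv=g&\textrm{in }\Omega\cap B_1\\
u=v=0&\textrm{in }B_1\setminus\Omega,
\end{array}\right.
\end{equation}
where $|f|\leq1$, $|g|\leq\lambda/4$, and $[f]_{C^{0,\beta}(B_1)}+[g]_{C^{0,\beta}(B_1)}\leq A$.
Then $u/v$ extends continuously to $\overline\Omega\cap B_{1/2}$.

Suppose also that one of the following two conditions holds for all $|h|\leq\frac18$:
\begin{itemize}
\item[(a)] $|K(x,y+h)-K(x,y)|\leq A|h|^\beta|y|^{-n-2s}$ for $x\in B_1$ and $|y|\geq\frac14$;
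\item[(b)] $\int_{|z|\geq3/4}|w(z+h)-w(z)|\,|z|^{-n-2s}dz\leq A|h|^\beta$ for $w=u$ and $w=v$.
\end{itemize}
Then,
\[\left\|\frac uv\right\|_{C^{0,\alpha}(\overline\Omega\cap B_{1/2})}\leq\frac{C}{1-s},\qquad\alpha=c\,(1-s).\]
Here $C$ and $c>0$ are determined by $n$, $s_0$, $\lambda$, $\Lambda$, $A$, $\beta$, and do not depend on $\Omega$.
\end{thm}

Conditions (a) and (b) only serve to control the effect of the values of $u$ and $v$ far from the point under study.
Under (b), nothing is required of $K$ in the variable $y$, so that every translation invariant operator in the class \eqref{L}-\eqref{ellipt} is covered.
As an application, solutions of the Dirichlet problem in any bounded open set are H\"older multiples of the torsion function; see Corollary \ref{cor-torsion}.

As in \cite{RS}, two functions solve the same linear equation when all their combinations do: \eqref{pb} means that $L(au+bv)=af+bg$ in the viscosity sense for all $a,b\in\R$.
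For pointwise solutions this is automatic.
If $M^\pm$ are the extremal operators of the class \eqref{L}-\eqref{ellipt}, it follows that
\begin{equation}\label{pb-M}
\left\{\begin{array}{ll}
M^+(au+bv)\geq-|a|-\frac\lambda4|b|&\textrm{in }\Omega\cap B_1,\quad\textrm{for all }a,b\in\R\\
u=v=0&\textrm{in }B_1\setminus\Omega.
\end{array}\right.
\end{equation}

Our second result assumes only \eqref{pb-M}, and thus applies to bounded measurable coefficients.
With $d(z)={\rm dist}(z,\R^n\setminus\Omega)$, let
\[J(x_0,r)=\int_{r<|z-x_0|<1/4}\frac{\min\{d(z),|z-x_0|\}^{2s}}{|z-x_0|^{n+2s}}\,dz.\]
For $x_0\in\partial\Omega$ the minimum is simply $d(z)$.

\begin{thm}\label{thm-meas}
Let $0<s_0\leq s<1$, let $\Omega\subset\R^n$ be an arbitrary open set, and let $u,v\in C(B_1)$ satisfy \eqref{norm} and \eqref{pb-M}.
Then $v>0$ in $\Omega\cap B_1$, and
\begin{equation}\label{bound}
|u|\leq\frac{C}{1-s}\,v\qquad\textrm{in }B_{3/4}.
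\end{equation}
Moreover, for all $x_0\in\overline\Omega\cap B_{1/2}$ and $r\in(0,\frac14]$,
\begin{equation}\label{osc1}
\osc_{\Omega\cap B_r(x_0)}\frac uv\leq\frac{C}{1-s}\,T_r(v;x_0)^{-c(1-s)}
\end{equation}
and
\begin{equation}\label{osc2}
\osc_{\Omega\cap B_r(x_0)}\frac uv\leq\frac{C}{1-s}\exp\bigl(-c(1-s)^2J(x_0,r)\bigr).
\end{equation}
Here $C$ and $c>0$ are determined by $n$, $s_0$, $\lambda$, $\Lambda$.
\end{thm}

This contains Theorems 1.1, 1.2, and 1.3 of \cite{RS}; see Remark \ref{rem-lip}.
For nonnegative harmonic functions of a Hunt process, the independence of $\Omega$ in \eqref{bound} is the result of \cite{CC}.
What \eqref{bound} adds is the right hand side, the formulation by extremal inequalities, and the sharp dependence on $s$.
The main novelty of Theorem \ref{thm-meas} is in \eqref{osc1}-\eqref{osc2}.

Our third result shows that $J$ is the right quantity, and that \eqref{Kx} cannot be dropped from Theorem \ref{thm-holder}.

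\begin{thm}\label{thm-wiener}
Let $s\in(0,1)$ and $\lambda<\Lambda$.
Let $\Omega$ be an open set with $0\in\partial\Omega$, such that for some $\mu_0>0$
\begin{equation}\label{density}
|B_r(z)\setminus\Omega|\geq\mu_0r^n\qquad\textrm{for all }z\in\partial\Omega,\ r\in(0,1).
\end{equation}
Then the following are equivalent.
\begin{itemize}
\item[(i)] $\displaystyle\int_{\Omega\cap B_1}\frac{d(z)^{2s}}{|z|^{n+2s}}\,dz=\infty$.
\item[(ii)] For every $L$ as in \eqref{L}-\eqref{ellipt}, and all nonnegative $u,v\in C(B_1)$ satisfying \eqref{norm} and \eqref{pb} with $f=g=0$, the quotient $u(x)/v(x)$ has a limit as $\Omega\ni x\to0$.
\end{itemize}
\end{thm}

For instance, (i) fails for $\Omega=\{x_n>|x'|^\gamma\}$ whenever $n\geq2$ and $\gamma\in(0,1)$.
Thus, with measurable coefficients the quotient can be discontinuous in H\"older domains of any exponent.
For thorns, (i) corresponds to the test for accessibility in \cite{BKK08}.

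Let us describe the proofs.
The starting point is a scale invariant comparison lemma, obtained by refining the bump function arguments of \cite{RS}.
To prove Theorem \ref{thm-meas} we run an oscillation decay as in \cite{Bog,RS}, but along the radii at which $T_r(v;x_0)$ increases by a fixed factor.
This is a quantitative form of the treatment of accessible points in \cite{BKK08,JK}, and it gives no decay when $T_r(v;x_0)$ stays bounded.
For Theorem \ref{thm-holder} we need a gain at every scale.
We get it by trapping in one interval both the values of $u/v$ and the quotient of the tails of $u$ and $v$.
(The latter is the quantity that identifies the boundary limit in \cite{BKK08,JK}.)
To allow rough kernels we move translations from the kernel to the solution, and use that nonnegative subsolutions are H\"older continuous in $L^1$, however wild their zero set is.

Section \ref{sec2} fixes the notation and recalls two interior estimates.
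Theorem \ref{thm-meas} is proved in Section \ref{sec3}, and Theorem \ref{thm-holder} in Section \ref{sec4}.
Section \ref{sec5} contains the proof of Theorem \ref{thm-wiener} and the examples for $s\to1$.
The $L^1$ estimate for subsolutions is proved in the Appendix.

\section{Preliminaries}\label{sec2}

We set $p=n+2s$, and call a constant \emph{universal} if it is determined by $n$, $s_0$, $\lambda$, $\Lambda$.
Unless we say otherwise, $C$ and $c$ are positive universal constants.
All functions $w$ are Borel and satisfy $\|w\|<\infty$.
Given a ball $B$, we denote by $X(B)$ the set of those $w$ which are continuous in $B$ and vanish in $B\setminus\Omega$.

With $\delta w(x,y)=\frac12(w(x+y)+w(x-y))-w(x)$, the extremal operators are
\[M^+w(x)=\int_{\R^n}\frac{\Lambda\,\delta w(x,y)^+-\lambda\,\delta w(x,y)^-}{|y|^p}\,dy,\qquad M^-w=-M^+(-w).\]
If a $C^2$ function touches $w$ from above at $x$, locally, then $Lw(x)$ and $M^\pm w(x)$ are well defined in $[-\infty,\infty)$.
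The viscosity inequality $Lw\geq f$ amounts to $Lw(x)\geq f(x)$ at all such points, and likewise for $M^\pm$ and for supersolutions.
This follows from monotone convergence; see \cite[Lemma 3.3]{CS09}.
We always use viscosity inequalities in this form.

Three elementary facts will be used repeatedly.
First, $|M^\pm\psi|\leq C\|\psi\|_{C^2(\R^n)}/(1-s)$.
Second, if $Z=0$ in $B_R$, then
\begin{equation}\label{trunc}
|M^\pm Z|\leq2^p\Lambda\int_{\R^n}|Z(z)|\,|z|^{-p}dz\qquad\textrm{in }B_{R/2}.
\end{equation}
Third, $\tilde w(x)=r^{-2s}w(rx)$ satisfies $M^\pm\tilde w(x)=(M^\pm w)(rx)$ and $\|\tilde w\|=T_r(w)$.

We need two results of Caffarelli and Silvestre, whose constants are uniform as $s\to1$.
Their kernels carry a factor $2-2s$, and we have rewritten the statements for our normalization.

\begin{thm}[{\cite[Theorem 5.1]{CS11}}]\label{thm-sub}
If $w\in C(\overline B_1)$ and $M^+w\geq-C_0$ in $B_1$, with $C_0\geq0$, then $w\leq C(\|w\|+C_0)$ in $B_{1/2}$.
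\end{thm}

\begin{thm}[{\cite[Theorem 10.4]{CS09}}]\label{thm-sup}
There is a universal $\sigma\in(0,1)$ with the following property.
If $w\geq0$ is bounded and continuous in $\R^n$, and $M^-w\leq C_0$ in $B_{2r}$, with $C_0\geq0$, then
\[\frac1{|B_r|}\int_{B_r}w^\sigma\leq C\bigl(w(0)+(1-s)C_0r^{2s}\bigr)^\sigma.\]
\end{thm}

In \cite{CS09} this is stated as a bound for $|\{w>t\}\cap B_r|$.
The form above follows by integrating in $t$, with a smaller exponent.

\begin{lem}\label{lem-bdd}
Let $w\in X(B_r)$ satisfy $M^+w\geq-C_0$ in $\Omega\cap B_r$, with $C_0\geq0$.
Then $M^+w^+\geq-C_0$ in $B_r$, and
\[w\leq Cr^{2s}\bigl(T_r(w)+C_0\bigr)\qquad\textrm{in }\overline B_{7r/8}.\]
\end{lem}

\begin{proof}
Let a test function touch $w^+$ from above at $x\in B_r$.
If $w^+(x)=0$, then $\delta w^+(x,\cdot)\geq0$.
Otherwise $x\in\Omega$, the same function touches $w$, and $\delta w^+(x,\cdot)\geq\delta w(x,\cdot)$.
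In both cases $M^+w^+(x)\geq-C_0$.
The bound follows by applying Theorem \ref{thm-sub}, rescaled, to $w^+$ in balls of radius $r/16$.
\end{proof}

\section{Proof of Theorem \ref{thm-meas}}\label{sec3}

We begin with the comparison lemma.
The number $q$ in it may have either sign: positivity of $w_2$ can come from its mass or from its right hand side.

\begin{lem}\label{lem-comp}
Let $w_1,w_2\in X(B_r)$, with $w_2\geq0$ in $\R^n$.
Let $P>0$ and $q\in\R$ be such that
\[M^+(aw_1-bw_2)\geq-aP+bq\quad\textrm{in }\Omega\cap B_r,\qquad\textrm{for all }a,b\geq0.\]
Suppose that $T_r(w_1)\leq P$ and $Q:=q+\lambda T_r(w_2)>0$.
Then,
\[w_2\geq c\,(1-s)\,\frac QP\,w_1\qquad\textrm{in }B_{3r/4}.\]
\end{lem}

\begin{proof}
By scaling we may take $r=1$.
The case $b=0$ and Lemma \ref{lem-bdd} give $w_1\leq C_1P$ in $\overline B_{7/8}$.
Fix a smooth $\psi$ with $0\leq\psi\leq1$, $\psi=0$ in $B_{3/4}$, and $\psi=1$ outside $B_{13/16}$.
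For $\kappa>0$ let
\[w=w_2-\kappa w_1,\qquad\Phi=w+\kappa C_1P\psi,\]
and suppose that $w<0$ somewhere in $B_{3/4}$.

Since $\Phi\geq0$ in $\overline B_{7/8}\setminus B_{13/16}$, the minimum of $\Phi$ over $\overline B_{7/8}$ is negative and is attained at some $x\in B_{13/16}$.
Then $w(x)<0$, so $x\in\Omega$, and $\Phi(x)-\kappa C_1P\psi$ touches $w$ from below at $x$.
Hence
\[M^-\Phi(x)\leq M^-w(x)+\kappa C_1P\,M^+\psi(x)\leq-q+\frac{C\kappa P}{1-s}.\]
Next, $\Phi-\Phi(x)\geq w$ in $\R^n$ and $\Phi-\Phi(x)\geq0$ in $B_{7/8}$.
That is, $\Phi-\Phi(x)\geq w^+-w^-\chi_{\R^n\setminus B_{7/8}}$.
As $|z-x|\leq1+|z|$, we get
\[M^-\Phi(x)\geq\lambda\int_{\R^n}\frac{w^+(z)}{|z-x|^p}\,dz-\Lambda\int_{|z|\geq7/8}\frac{w^-(z)}{|z-x|^p}\,dz\geq\lambda\|w^+\|-C\|w^-\|.\]
Since $w^+\geq w_2-\kappa|w_1|$ and $w^-\leq\kappa|w_1|$, the last expression is at least $\lambda\|w_2\|-C\kappa P$.

Altogether, $Q\leq C_2\kappa P/(1-s)$.
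This is false for $\kappa=(1-s)Q/(2C_2P)$, so for this $\kappa$ we have $w\geq0$ in $B_{3/4}$.
\end{proof}

\begin{proof}[Proof of \eqref{bound}]
Use Lemma \ref{lem-comp} with $r=1$, $w_1=\pm u$, $w_2=v$, $P=1$, and $q=-\lambda/4$.
Note also that $v>0$ in $\Omega\cap B_1$, because at a zero $x$ we would have $\lambda/4\geq M^-v(x)\geq\lambda\|v\|=\lambda$.
\end{proof}

Now fix $x_0\in\overline\Omega\cap B_{1/2}$.
We move $x_0$ to the origin and multiply $u$ by a small constant $c(1-s)$.
After this, $u,v\in X(B_{1/2})$ satisfy the inequalities of \eqref{pb-M} in $\Omega\cap B_{1/2}$, and
\begin{equation}\label{setting}
|u|\leq v\quad\textrm{in }B_{1/4},\qquad T_{1/4}(u)+T_{1/4}(v)\leq C.
\end{equation}
We refer to this as the \emph{centered setting}, and we write in it
\[V(r)=T_r(v).\]
The function $V$ is continuous and strictly decreasing.
For $r\leq\frac12$ and $t\in(0,1]$,
\begin{equation}\label{V}
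V(r)\geq1,\qquad V(tr)\leq t^{-p}V(r),\qquad\int_{|z|\geq r}v\,|z|^{-p}dz\leq2^pV(r).
\end{equation}
The first inequality comes from \eqref{norm} and $r+|z-x_0|\leq1+|z|$.
The next three lemmas are stated in the centered setting.

\begin{lem}\label{lem-step}
Let $4r\leq R\leq\frac14$, let $w\in X(B_R)$ be nonnegative in $B_R$, and let $W=w\chi_{B_R}$.
Suppose that
\begin{equation}\label{step-hyp}
M^+(av-bW)\geq-\tfrac\lambda4a+bq\quad\textrm{in }\Omega\cap B_{2r},\qquad\textrm{for all }a,b\geq0,
\end{equation}
and that $q+\lambda T_{2r}(W)\geq\mu V(r)$ for some $\mu>0$.
Then $w\geq c(1-s)\mu\,v$ in $B_r$.
\end{lem}

\begin{proof}
This is Lemma \ref{lem-comp} in $B_{2r}$, with $w_1=v$, $w_2=W$, and $P=(1+\lambda)V(r)$.
\end{proof}

\begin{lem}\label{lem-osc}
For all $r\leq\frac14$ we have $\osc_{\Omega\cap B_r}(u/v)\leq CV(r)^{-c(1-s)}$.
\end{lem}

\begin{proof}
Let $H\geq4^{n+2}$ and $\theta\in[\frac12,1)$ be constants to be fixed below.
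Set $r_0=\frac14$, and define $r_k$ by
\[V(r_k)=H^kV(r_0)\]
for as long as such a radius exists.
By \eqref{V}, $r_{k+1}\leq r_k/4$.
We construct nested closed intervals $I_k$ of length $\omega_k=2\theta^k$ such that $u/v\in I_k$ in $\Omega\cap B_{r_k}$.
We start from $I_0=[-1,1]$.

Suppose that $I_0,\dots,I_k=[m,m+\omega_k]$ are given and that $r_{k+1}$ exists.
Write $R=r_k$ and $r=r_{k+1}$.
The functions $u-mv$ and $(m+\omega_k)v-u$ are nonnegative in $B_R$, and their sum is $\omega_kv$.
Hence, for one of them, which we call $w$, the truncation $W=w\chi_{B_R}$ satisfies
\[T_{2r}(W)\geq\frac{\omega_k}2T_{2r}(v\chi_{B_R})\geq\frac{\omega_k}2\bigl(2^{-p}V(r)-2^pV(R)\bigr).\]
For $j<k$ we have $|w|\leq\omega_jv\leq2^{k-j}\omega_kv$ in $B_{r_j}$.
Also, $\omega_kV(R)\geq1$.
Using \eqref{setting} and \eqref{V}, we find
\[\int_{|z|\geq R}\frac{|w|}{|z|^p}\,dz\leq C+2^p\sum_{j<k}\omega_jV(r_{j+1})\leq C+2^{p+1}\omega_kV(R)\sum_{i\geq0}\Bigl(\frac2H\Bigr)^i\leq C\omega_kV(R),\]
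with $C$ independent of $H$ and $\theta$.
By \eqref{pb-M} and \eqref{trunc}, inequality \eqref{step-hyp} then holds with $q=-C\omega_kV(R)$.
Since $V(R)=V(r)/H$,
\[q+\lambda T_{2r}(W)\geq\Bigl(\lambda2^{-p-1}-\frac CH\Bigr)\omega_kV(r)\geq\lambda2^{-n-4}\omega_kV(r)\]
once $H$ is a large universal constant.
Lemma \ref{lem-step} yields $w\geq c_0(1-s)\omega_kv$ in $B_r$, with $c_0\leq\frac12$ universal.
We fix $\theta=1-c_0(1-s)$, and obtain $I_{k+1}$ by removing a piece of length $(1-\theta)\omega_k$ from the corresponding end of $I_k$.

Finally, given $r\leq\frac14$, let $k$ be the largest integer with $H^kV(r_0)\leq V(r)$.
Then $r_k$ exists and $r\leq r_k$.
With $\gamma=\log(1/\theta)/\log H\in[c(1-s),1]$,
\[\osc_{\Omega\cap B_r}\frac uv\leq4\theta^{k+1}\leq4\left(\frac{V(r)}{V(r_0)}\right)^{-\gamma}\leq CV(r)^{-c(1-s)}.\qedhere\]
\end{proof}

It remains to bound $V$ from below in terms of the geometry.

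\begin{lem}\label{lem-growth}
For all $r\leq\frac14$ we have $V(r)\geq c\exp\bigl(c(1-s)J(0,r)\bigr)$.
\end{lem}

\begin{proof}
Let $z\in\Omega\cap B_{1/4}$, $z\neq0$, and $\varrho=\varrho(z)=\min\{d(z),|z|\}$.
We first argue as in \cite[Theorem 2.2]{RS}.
Fix $\psi_0\in C_c^\infty(B_{1/2})$ with $0\leq\psi_0\leq1=\psi_0(0)$, let $\psi=\psi_0((\cdot-z)/\varrho)$, and let $t$ be the largest number with $v\geq t\psi$.
Then $0<t\leq v(z)$, and $v(x)=t\psi(x)$ at some $x\in B_{\varrho/2}(z)\subset\Omega\cap B_{1/2}$.
Therefore
\[\lambda\int_{\R^n}\frac{v(y)-t\psi(y)}{|y-x|^p}\,dy=M^-(v-t\psi)(x)\leq\frac\lambda4+\frac{Ct\varrho^{-2s}}{1-s}.\]
As $|y-x|\leq\varrho+|y-z|\leq2|z|+|y|$, the left hand side is at least $\lambda V(2|z|)-Ct\varrho^{-2s}$.
By \eqref{V} we conclude that
\[v(z)\geq c(1-s)\varrho(z)^{2s}V(|z|).\]
This is trivially true for $z\notin\Omega$ as well.

Let $N(r)=1+\int_{|z|\geq r}v|z|^{-p}dz$.
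Then $N\leq CV$, and so
\[-N'(r)=r^{-p}\int_{\partial B_r}v\geq c(1-s)N(r)\,r^{-p}\int_{\partial B_r}\varrho^{2s},\qquad0<r<\tfrac14.\]
Integrating, and using $N(\frac14)\geq1$, we get $N(r)\geq\exp(c(1-s)J(0,r))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-meas}]
We have already proved \eqref{bound} and the positivity of $v$.
Going back to the original $u$ and $x_0$, Lemma \ref{lem-osc} is \eqref{osc1}.
Together with Lemma \ref{lem-growth}, it gives \eqref{osc2}.
\end{proof}

\begin{rem}\label{rem-lip}
Suppose that, for all $x_0\in\overline\Omega\cap B_{1/2}$ and $t\leq\frac14$, the set $\Omega\cap B_t(x_0)$ contains a ball $B_{\kappa t}(y)$, with $\kappa>0$ fixed.
This is the case for Lipschitz domains.
The integral of the integrand of $J$ over $B_{\kappa t/2}(y)\setminus B_{\kappa t/4}(x_0)$ is at least $c(n,\kappa)>0$, and these sets are disjoint for $t=\frac14(\kappa/4)^k$, $k\geq0$.
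Thus $J(x_0,r)\geq c_\kappa\log(1/r)-C_\kappa$, and \eqref{osc2} shows that $u/v$ is H\"older continuous in $\overline\Omega\cap B_{1/2}$.
\end{rem}

\section{Proof of Theorem \ref{thm-holder}}\label{sec4}

In this section $L$, $u$, $v$ are as in Theorem \ref{thm-holder}.
We fix $x_0\in\overline\Omega\cap B_{1/2}$ and work in the centered setting, translating $K$, $f$, $g$ and rescaling $f$ accordingly.

For $w=au+bv$ and $|x|<R\leq\frac14$, define
\[F_R[w](x)=\int_{|z|\geq R}w(z)K(x,z-x)\,dz-af(x)-bg(x),\qquad\ell_R(w)=F_R[w](0).\]
Both are regarded as linear functions of $(a,b)$.
By the symmetry of $K$, for every $a'\in\R$ we have
\begin{equation}\label{eq-trunc}
L(a'v-w\chi_{B_R})=a'g+F_R[w]\qquad\textrm{in }\Omega\cap B_R.
\end{equation}

First, we check that $\ell_r(v)$ is comparable to $V(r)$.

\begin{lem}\label{lem-ell}
There is a universal $r_0\leq\frac14$, which is a power of $\frac12$, such that
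\[cV(r)\leq\ell_r(v)\leq CV(r)\qquad\textrm{for all }r\leq r_0.\]
\end{lem}

\begin{proof}
The upper bound follows from \eqref{V}.
For $R\leq\frac12$, Lemma \ref{lem-bdd} gives $v\leq CR^{2s}V(R)$ in $B_{R/2}$.
Hence
\[\int_{B_{\tau R}}\frac{v(z)}{(R+|z|)^p}\,dz\leq C\tau^nV(R)\leq\frac12V(R)\]
if $\tau\leq\frac12$ is a small universal power of $\frac12$.
For $r=\tau R$ we deduce
\[\ell_r(v)\geq\frac\lambda2V(R)-\frac\lambda4\geq\frac\lambda4V(R)\geq\frac\lambda4\tau^pV(r).\]
So we can take $r_0=\tau/2$.
\end{proof}

We say that a closed interval $I\subset[-1,1]$ is \emph{admissible at scale} $R\leq r_0$ if
\[\frac uv\in I\quad\textrm{in }\Omega\cap B_R\qquad\textrm{and}\qquad\frac{\ell_R(u)}{\ell_R(v)}\in I.\]
Since $|\ell_{r_0}(u)|\leq C$, after multiplying $u$ by one more universal constant we may assume that $[-1,1]$ is admissible at scale $r_0$.

Second, we show how to shrink an admissible interval.
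In contrast with Lemma \ref{lem-osc}, no growth of $V$ is needed.

\begin{lem}\label{lem-shrink}
There are universal $\varepsilon>0$ and $c_1\in(0,\frac12]$ for which the following is true, with $\theta=1-c_1(1-s)$.
Let $I$ be admissible at scale $R$ and have length $\omega>0$.
Let $r\leq R/4$, and suppose that
\begin{equation}\label{flat}
\sup_{B_{2r}}\bigl|F_R[u-mv]-\ell_R(u-mv)\bigr|\leq\varepsilon\omega V(R)\qquad\textrm{for all }m\in I.
\end{equation}
Then some interval $I'\subset I$ of length $\theta\omega$ is admissible at scale $r$.
\end{lem}

\begin{proof}
Write $I=[m,m+\omega]$, $w_1=u-mv$, and $w_2=(m+\omega)v-u$.
Admissibility says that $w_i\geq0$ in $B_R$ and $\ell_R(w_i)\geq0$.
It follows that
\begin{equation}\label{ell-r}
\ell_r(w_i)=\ell_R(w_i)+\int_{B_R\setminus B_r}w_i(z)K(0,z)\,dz\geq0,
\end{equation}
so $I$ is admissible at scale $r$ too.
As $w_1+w_2=\omega v$, one of the two functions, which we call $w$, satisfies
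\begin{equation}\label{half}
\ell_r(w)\geq\frac\omega2\,\ell_r(v).
\end{equation}
Let $W=w\chi_{B_R}$.
For $|z|\geq r$ we have $K(0,z)\leq3^p\Lambda(2r+|z|)^{-p}$.
Using \eqref{ell-r}, $\ell_R(w)\geq0$, \eqref{half}, and Lemma \ref{lem-ell}, we get
\[\ell_R(w)+\lambda T_{2r}(W)\geq\frac{\lambda}{3^p\Lambda}\,\ell_r(w)\geq2\varepsilon\omega V(r)\]
for a universal $\varepsilon>0$.
This is our choice of $\varepsilon$.

By \eqref{eq-trunc}, \eqref{flat}, and $V(R)\leq V(r)$, inequality \eqref{step-hyp} holds with $q=\ell_R(w)-\varepsilon\omega V(r)$.
Lemma \ref{lem-step}, with $\mu=\varepsilon\omega$, gives
\[w\geq c_1(1-s)\omega\,v\qquad\textrm{in }B_r,\]
where we may take $c_1\leq\frac12$.
By \eqref{half}, also $\ell_r(w)\geq c_1(1-s)\omega\,\ell_r(v)$.
We can therefore remove a piece of length $c_1(1-s)\omega$ from the corresponding end of $I$.
\end{proof}

Third, we need tools to verify \eqref{flat}.
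If $Z=0$ in $B_R$ and $|x|\leq R/2$, let
\[E(Z;x)=\int_{\R^n}Z(z)\bigl(K(x,z-x)-K(0,z)\bigr)dz.\]
A change of variables gives
\begin{equation}\label{E}
\begin{split}
E(Z;x)={}&\int_{\R^n}Z(x+y)\bigl(K(x,y)-K(0,y)\bigr)dy\\
&+\int_{\R^n}\bigl(Z(x+y)-Z(y)\bigr)K(0,y)\,dy.
\end{split}
\end{equation}
The first integral is controlled by \eqref{Kx}.
For the second one we use the next estimate, whose proof is in the Appendix.

\begin{lem}\label{lem-L1}
There is a universal $\beta_0\in(0,1)$ with the following property.
If $w\in C(B_1)$ satisfies $w\geq0$ in $\R^n$, $\|w\|\leq1$, and $M^+w\geq-1$ in $B_1$, then
\[\int_{B_{3/4}}|w(x+h)-w(x)|\,dx\leq C|h|^{\beta_0}\qquad\textrm{for }|h|\leq\tfrac18.\]
\end{lem}

By Lemma \ref{lem-bdd}, this applies to the positive and negative parts of any solution in $\Omega\cap B_1$ that vanishes in $B_1\setminus\Omega$.

For the rest of the section, constants may also depend on $A$ and $\beta$.
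Decreasing $\beta$ and doubling $A$, we assume that $\beta\leq\beta_0$.

\begin{lem}\label{lem-annulus}
Let $t\leq\frac18$, and let $W\in X(B_{4t})$ satisfy $|LW|\leq P$ in $\Omega\cap B_{4t}$ and $T_{4t}(W)\leq P$.
Then,
\[\bigl|E(W\chi_{B_{2t}\setminus B_t};x)\bigr|\leq CP\,(|x|/t)^\beta\qquad\textrm{for }|x|\leq t/2.\]
\end{lem}

\begin{proof}
Lemmas \ref{lem-bdd} and \ref{lem-L1}, rescaled and applied to $W^\pm$, give
\[\sup_{B_{3t}}|W|\leq Ct^{2s}P,\qquad\int_{B_{3t}}|W(x+y)-W(y)|\,dy\leq Ct^pP\,(|x|/t)^\beta.\]
Let $\chi=\chi_{B_{2t}\setminus B_t}$ and $Z=W\chi$.
Both integrands in \eqref{E} vanish unless $t/2\leq|y|\leq5t/2$.
By \eqref{Kx}, the first integral is bounded by $CP|x|^\beta$.
In the second one we use $K(0,y)\leq Ct^{-p}$ and
\begin{equation}\label{product}
|Z(x+y)-Z(y)|\leq|W(x+y)-W(y)|+|W(y)|\,|\chi(x+y)-\chi(y)|.
\end{equation}
The last factor is supported in a set of measure at most $Ct^{n-1}|x|$, and the claim follows.
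\end{proof}

\begin{lem}\label{lem-far}
Suppose that {\rm(a)} or {\rm(b)} holds, and let $w=u-mv$ with $|m|\leq1$.
Then,
\[\bigl|F_{1/4}[w](x)-F_{1/4}[w](0)\bigr|\leq C|x|^\beta\qquad\textrm{for }|x|\leq\tfrac18.\]
\end{lem}

\begin{proof}
As $f$ and $g$ are H\"older continuous, we only have to bound $E(Z;x)$ for $Z=w\chi_{\R^n\setminus B_{1/4}}$.
Under (a), we have $|K(x,z-x)-K(0,z)|\leq C|x|^\beta|z|^{-p}$ for $|z|\geq\frac14$, which is enough.

Under (b), we apply Lemmas \ref{lem-bdd} and \ref{lem-L1} to $w^\pm$ in the original unit ball.
Combined with (b), they give, in the centered coordinates, $|w|\leq C$ in $\overline B_{3/8}$ and $\|w(x+\cdot)-w\|\leq C|x|^\beta$.
The integrands in \eqref{E} vanish for $|y|<\frac18$.
The first integral is at most $C|x|^\beta$ by \eqref{Kx}.
So is the second one, by \eqref{product} with $W=w$ and $\chi=\chi_{\R^n\setminus B_{1/4}}$.
\end{proof}

We can now prove the main result.

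\begin{proof}[Proof of Theorem \ref{thm-holder}]
\emph{Step 1: continuity.}
For fixed $R$, the functions $F_R[u]$ and $F_R[v]$ are continuous at the origin.
This follows from \eqref{E}, \eqref{Kx}, and the continuity of translations with respect to $\|\cdot\|$.
Hence, for any interval of positive length admissible at scale $R$, condition \eqref{flat} holds if $r$ is small enough.
Iterating Lemma \ref{lem-shrink}, we find that $\osc_{\Omega\cap B_r}(u/v)\to0$ as $r\to0$.
Since $x_0$ was arbitrary, $u/v$ extends continuously to $\overline\Omega\cap B_{1/2}$.

\emph{Step 2: iteration along geometric radii.}
Assume now (a) or (b).
Let $\rho$ be a power of $\frac12$ with $\rho^\beta\leq\frac14$, to be fixed below.
No constant $C$ in this step depends on $\rho$.
Set
\[r_k=\rho^kr_0,\qquad\omega_k=2\theta^k\geq2^{1-k}.\]
We claim that there are nested intervals $I_k$ of length $\omega_k$, admissible at scale $r_k$, with $I_0=[-1,1]$ and
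\begin{equation}\label{flat-k}
\sup_{B_{2r_{k+1}}}\bigl|F_{r_k}[u-mv]-\ell_{r_k}(u-mv)\bigr|\leq\varepsilon\omega_kV(r_k)\qquad\textrm{for all }m\in I_k.
\end{equation}
Suppose that $I_0,\dots,I_k$ have been found, and that \eqref{flat-k} holds for all indices smaller than $k$.
It suffices to prove \eqref{flat-k} for $k$, since Lemma \ref{lem-shrink} then provides $I_{k+1}$.

Let $m\in I_k$, $w=u-mv$, and $|x|<2r_{k+1}\leq r_k/2$.
We decompose
\begin{equation}\label{decomp}
F_{r_k}[w](x)-\ell_{r_k}(w)=F_{1/4}[w](x)-F_{1/4}[w](0)+\sum_tE(w\chi_{B_{2t}\setminus B_t};x),
\end{equation}
where $t$ runs over the powers of $\frac12$ in $[r_k,\frac18]$.

Consider first the terms with $t\geq\max\{r_1,r_k\}$.
We have $|Lw|\leq C$ in $\Omega\cap B_{1/2}$, and $T_{4t}(w)\leq2V(4t)+C$ by \eqref{setting}.
So Lemma \ref{lem-annulus} applies with $W=w$ and $P=CV(r_k)$.
These terms, together with the difference estimated in Lemma \ref{lem-far}, contribute at most
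\[C|x|^\beta+CV(r_k)\left(\frac{|x|}{\max\{r_1,r_k\}}\right)^\beta\leq C\rho^{\beta\max\{k,1\}}V(r_k)\leq C\rho^\beta\omega_kV(r_k).\]

Each remaining $t$ satisfies $r_{j+1}\leq t\leq r_j/2$ for some $1\leq j\leq k-1$.
For these we take $W=w\chi_{B_{r_{j-1}}}$, which agrees with $w$ in $B_{4t}$.
Since $m\in I_{j-1}$, admissibility and Lemma \ref{lem-ell} give
\[|W|\leq\omega_{j-1}v\quad\textrm{in }\R^n,\qquad|\ell_{r_{j-1}}(w)|\leq C\omega_{j-1}V(r_{j-1}).\]
By \eqref{eq-trunc}, and by \eqref{flat-k} for the index $j-1$,
\[|LW|\leq C\omega_{j-1}V(r_{j-1})\qquad\textrm{in }\Omega\cap B_{2r_j}\supset\Omega\cap B_{4t}.\]
Moreover, $T_{4t}(W)\leq\omega_{j-1}V(4t)$.
As $V$ is decreasing and $\theta\geq\frac12$, Lemma \ref{lem-annulus} applies with $P=C2^{k-j}\omega_kV(r_k)$.
The terms that correspond to a given $j$ thus contribute at most
\[C2^{k-j}\omega_kV(r_k)\left(\frac{|x|}{r_{j+1}}\right)^\beta\leq C(2\rho^\beta)^{k-j}\omega_kV(r_k).\]

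Summing over $j\leq k-1$, and using $2\rho^\beta\leq\frac12$, we see that \eqref{decomp} is bounded in absolute value by $C\rho^\beta\omega_kV(r_k)$.
We fix $\rho$ so that $C\rho^\beta\leq\varepsilon$, and the claim is proved.

\emph{Step 3: conclusion.}
Let $\alpha_0=\log\theta/\log\rho$, so that $c(1-s)\leq\alpha_0\leq1$.
In terms of the original functions, Step 2 gives
\[\osc_{\Omega\cap B_r(x_0)}\frac uv\leq\frac C{1-s}\,r^{\alpha_0}\qquad\textrm{for all }r\leq r_0.\]
This holds at every $x_0\in\overline\Omega\cap B_{1/2}$, whether on the boundary or not.
Together with \eqref{bound}, it is the desired estimate.
\end{proof}

We close the section with the application to the Dirichlet problem.
In smooth domains the torsion function $\phi$ is comparable to $d^s$, so this is a counterpart for rough sets of the regularity of $u/d^s$.

\begin{cor}\label{cor-torsion}
Let $L$ satisfy \eqref{L}-\eqref{ellipt} and \eqref{Kx}, and let $\Omega\subset B_{1/2}$ be open.
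Let $u,\phi\in C(\R^n)$ vanish outside $\Omega$ and solve $Lu=f$, $L\phi=-1$ in $\Omega$, in the sense of \eqref{pb}.
Then,
\[\|u/\phi\|_{C^{0,\alpha}(\overline\Omega)}\leq C\|f\|_{C^{0,\beta}(B_1)},\]
where $\alpha>0$ and $C$ are determined by $n$, $s$, $\lambda$, $\Lambda$, $A$, $\beta$.
\end{cor}

\begin{proof}
We may assume $\|f\|_{C^{0,\beta}(B_1)}\leq1$.
Evaluating the equations at extremum points gives $0\leq\phi\leq C$ and $|u|\leq C$.
By Lemmas \ref{lem-bdd} and \ref{lem-L1}, $\|w(\cdot+h)-w\|_{L^1(\R^n)}\leq C|h|^{\beta_0}$ for $w=u,\phi$ and $|h|\leq\frac18$.

Fix a nontrivial $\psi\geq0$ in $C_c^\infty(B_3\setminus\overline B_2)$.
In $B_1$, the function $L\psi$ is H\"older continuous and comparable to $1$.
Given $x_0\in\overline\Omega$, let $v=\phi+\psi/L\psi(x_0)$.
Then $Lv=g$ in $\Omega$, with $g(x_0)=0$ and $[g]_{C^{0,\beta}(B_1)}\leq C$.
Also, $c\leq T_\varrho(v;x_0)\leq C\varrho^{-2s}$ for $\varrho\leq\frac12$.
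The function
\[\tilde v(x)=\frac{v(x_0+\varrho x)}{\varrho^{2s}T_\varrho(v;x_0)}\]
has $\|\tilde v\|=1$, and solves the rescaled equation with right hand side at most $C\varrho^\beta$ in absolute value.
Fix $\varrho$ so that $C\varrho^\beta\leq\lambda/4$.
Then Theorem \ref{thm-holder}(b) applies to $\tilde v$ and a fixed multiple of $u(x_0+\varrho\,\cdot)$.
This bounds $u/\phi$ in $C^{0,\alpha}(\overline\Omega\cap B_{\varrho/2}(x_0))$, uniformly in $x_0$.
\end{proof}

\section{Optimality of the results}\label{sec5}

We first prove the criterion for continuity.
In this proof the constants may depend on $s$ and $\Omega$.

\begin{proof}[Proof of Theorem \ref{thm-wiener}]
That (i) implies (ii) follows from \eqref{osc2}.
Suppose that the integral in (i) is finite.
We construct a counterexample to (ii); the normalization \eqref{norm} can be restored by multiplying by constants.

Let $L_0$ be the operator with kernel $K_0(y)=\frac{\lambda+\Lambda}2|y|^{-p}$, a multiple of the fractional Laplacian.
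For $r\leq1$, let $G_r$ be the Green operator of $\Omega\cap B_r$, so that $-L_0G_rF=F$ in $\Omega\cap B_r$ and $G_rF=0$ elsewhere.
We use the following standard facts; see \cite{BKK08,KLL}.
The operator $G_r$ has a nonnegative integral kernel, which increases with $r$.
For bounded $F$, the function $G_rF$ is the weak solution in $H^s(\R^n)$, and it is smooth in $\Omega\cap B_r$ if $F$ is.
It is continuous in $\R^n$, because by \eqref{density} all boundary points of $\Omega\cap B_r$ are regular.

Let $\chi_R$ denote the characteristic function of $\R^n\setminus B_R$, and set
\[u_0=\chi_6+G_1(L_0\chi_6),\qquad v=\chi_2+G_1(L_0\chi_2).\]
Note that $L_0\chi_6$ and $L_0\chi_2$ are smooth and positive in $\overline B_1$.
Thus $u_0,v\in X(B_1)$ are nonnegative, and $L_0u_0=L_0v=0$ in $\Omega\cap B_1$.

\emph{Step 1.}
Let $\phi_r=G_r1$.
We claim that there is $c_*>0$ such that
\begin{equation}\label{inacc}
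\phi_r\geq c_*v\quad\textrm{in }B_{r/2},\qquad\textrm{for all }r\leq1.
\end{equation}
Let $V(r)=T_r(v)$.
Lemma \ref{lem-comp}, with $w_1=v$, $w_2=\phi_r$, $P=V(r)$, and $q=1$, gives
\begin{equation}\label{v-phi}
v\leq CV(r)\phi_r\qquad\textrm{in }B_{r/2}.
\end{equation}
So we need to show that $V$ is bounded.

By \eqref{density}, $\int_{\R^n\setminus\Omega}K_0(x-y)\,dy\geq c\,d(x)^{-2s}$ for $x\in\Omega\cap B_1$.
Testing the equation for $\phi_r$ with $\phi_r$ itself,
\[\int\phi_r=\frac12\iint|\phi_r(x)-\phi_r(y)|^2K_0(x-y)\,dx\,dy\geq c\int_{\Omega\cap B_r}\frac{\phi_r^2}{d^{2s}}.\]
By the Cauchy-Schwarz inequality, $\int\phi_r\leq C\int_{B_r}d^{2s}$.
Then \eqref{v-phi} yields
\[r^{-p}\int_{B_{r/2}}v\leq Ca(r)V(r),\qquad a(r):=r^{-p}\int_{B_r}d^{2s}.\]
Our assumption implies that $\sum_ka(2^{-k})\leq C\int_{B_1}d^{2s}|z|^{-p}dz<\infty$.

Let $N(r)=\int_{|z|\geq r}v|z|^{-p}dz$.
We have $V(r)\leq N(r/2)+Ca(r)V(r)$.
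Hence, for $r=2^{-k}$ with $k$ large, $V(r)\leq2N(r/2)$ and
\[N(r/4)\leq N(r/2)+4^pr^{-p}\int_{B_{r/2}}v\leq\bigl(1+Ca(r)\bigr)N(r/2).\]
The product of these factors converges.
So $N$ and $V$ are bounded, and \eqref{inacc} holds.

\emph{Step 2.}
We find $\xi\in C^\infty(\R^n\setminus\{0\})$, with $|\xi|\leq1$, such that $G_1\xi/v$ has no limit at the origin.

Let $\eta\in C_c^\infty(B_2)$ be radially nonincreasing, with $\eta=1$ in $B_1$.
For $r\leq\frac12$, set $\eta_r=\eta(\cdot/r)$ and $\vartheta_r=G_1\eta_r/v$.
By Theorem \ref{thm-holder}, $\vartheta_r$ has a finite limit $l(r)$ at the origin, and $l(r)$ is nondecreasing in $r$.
Since $G_1\eta_r\geq\phi_r$, \eqref{inacc} gives $l:=\inf_rl(r)\geq c_*$.
On the other hand, $\vartheta_r(x)\to0$ as $r\to0$ for each fixed $x\in\Omega\cap B_1$, by dominated convergence.

Pick $\rho_1$ with $l(\rho_1)<\frac{11}{10}l$.
Given $\rho_j$, choose first $x_j\in\Omega\cap B_{\rho_j}$ and then $\rho_{j+1}<\rho_j/2$ so that
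\[\vartheta_{\rho_1}(x_j)<\tfrac{11}{10}l,\qquad\vartheta_{\rho_j}(x_j)>\tfrac9{10}l,\qquad\vartheta_{\rho_{j+1}}(x_j)<\tfrac1{10}l.\]
Define $\xi=\sum_{j\geq1}(-1)^j(\eta_{\rho_j}-\eta_{\rho_{j+1}})$.
The differences in this sum are nonnegative, and add up to at most $\eta_{\rho_1}$.
Thus $|\xi|\leq1$ and $(-1)^j\xi\geq2(\eta_{\rho_j}-\eta_{\rho_{j+1}})-\eta_{\rho_1}$, which gives
\[(-1)^j\,\frac{G_1\xi(x_j)}{v(x_j)}\geq\frac l2\qquad\textrm{for all }j.\]

\emph{Step 3.}
We turn the right hand side $\xi$ into a coefficient.
Let $\zeta$ be a bounded even function, supported in $\{3<|y|<5\}\cup\{7<|y|<9\}$, with integral $-1$ over the first annulus and $1$ over the second.
Let
\[K(x,y)=K_0(y)+\kappa\,\xi(x)\zeta(y),\qquad u=u_0+\kappa\,G_1\xi.\]
For small $\kappa>0$, the kernel $K$ satisfies \eqref{ellipt}, and $u=\chi_6+G_1(L_0\chi_6+\kappa\xi)\geq0$.
The corresponding operator is
\[Lw(x)=L_0w(x)+\kappa\,\xi(x)\int_{\R^n}w(x+y)\zeta(y)\,dy.\]
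For $x\in B_1$, the last integral equals $0$ if $w=v$, and $1$ if $w=u$.
Since $L_0u=-\kappa\xi$, we get $Lu=Lv=0$ pointwise in $\Omega\cap B_1$.
Finally, $u_0/v$ has a limit at the origin by Theorem \ref{thm-holder}, and so by Step 2 the quotient $u/v$ has none.
\end{proof}

We next show that the dependence on $s$ in Theorem \ref{thm-holder} and in \eqref{bound} is sharp.
In both examples $s\geq\frac34$, $K=\lambda|y|^{-p}$, and $\Omega=\{x_n\neq0\}$.
The functions $x_n$ and $|x_n|^{2s-1}$ solve $Lw=0$ in $\Omega$, the second one being a multiple of the one-dimensional fundamental solution.

\begin{rem}[The exponent]
The quotient of these two solutions is ${\rm sign}(x_n)|x_n|^{2-2s}$.
Thus the exponent in Theorem \ref{thm-holder} cannot exceed $2(1-s)$.
We do not identify the best value of $c$.
\end{rem}

\begin{rem}[The constant]
The solution $w=|x_n|^{2s-1}-2^{2s-2}x_n$ is negative exactly where $x_n>2$.
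Let $v=w^+$ and $u(x)=v(-x)$.
As $s\to1$ we have $w\to2x_n^-$, so by dominated convergence $\|w^-\|\to0$, while $\|u\|=\|v\|$ has a positive limit.
In $\Omega\cap B_1$ we have $Lv=Lw^-$, and $\|Lw^-\|_{C^1(B_1)}\leq C\|w^-\|$.
Hence, for $s$ close to $1$, the pair $u/\|v\|$, $v/\|v\|$ satisfies the hypotheses of Theorems \ref{thm-holder} and \ref{thm-meas}.
At the point $e_n/4$,
\[u\geq\frac14\qquad\textrm{and}\qquad v=\frac14\bigl(4^{2-2s}-2^{2s-2}\bigr)\leq C(1-s).\]
So the factor $1/(1-s)$ is needed.
\end{rem}

\section{Appendix: Translations of subsolutions}

Here we prove Lemma \ref{lem-L1}.
It is in the spirit of the $W^{2,\epsilon}$ estimate of Lin \cite{Lin} and its nonlocal version by Yu \cite{Yu}, but we derive it directly from Theorem \ref{thm-sup}.
The idea is to apply the weak Harnack inequality around every point and to integrate the result.

\begin{proof}[Proof of Lemma \ref{lem-L1}]
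\emph{Step 1: localization.}
By Lemma \ref{lem-bdd} with $\Omega=\R^n$, we have $w\leq C_1$ in $\overline B_{7/8}$.
In particular, we may assume that $|h|\leq\frac1{16}$.
Take a smooth $\psi$ with $0\leq\psi\leq1$, $\psi=0$ in $B_{13/16}$, and $\psi=1$ outside $B_{27/32}$, and let
\[W=\bigl(w\chi_{B_{7/8}}-C_1\psi\bigr)^+.\]
Then $W$ is continuous, $0\leq W\leq C_1$, $W=w$ in $B_{13/16}$, and $W=0$ outside $B_{27/32}$.
In $B_{27/32}$ we have $M^+(w\chi_{B_{7/8}}-C_1\psi)\geq-C/(1-s)$.
As in Lemma \ref{lem-bdd}, it follows that
\[M^+W\geq-\frac C{1-s}\qquad\textrm{in }\R^n.\]
With $\sigma$ as in Theorem \ref{thm-sup}, define
\[S_r(x)=\max_{\overline B_r(x)}W,\qquad D(r)=\int_{B_3}(S_r-W)^\sigma dx.\]
The function $D$ is nondecreasing, and bounded on $(0,\infty)$ by a universal constant.

\emph{Step 2: an inequality for $D$.}
Fix $r\leq1$ and $x\in\R^n$, and set
\[\Sigma=\sum_{j\geq1}8^{-2sj}\bigl(S_{8^jr}(x)-S_r(x)\bigr),\qquad\Psi=\bigl(S_{8r}(x)-W\bigr)^+.\]
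We have $\Psi=S_{8r}(x)-W+(W-S_{8r}(x))^+$.
The last term vanishes in $B_{8r}(x)$, and is at most $S_{8^jr}(x)-S_r(x)$ in $B_{8^jr}(x)$.
Therefore
\[M^-\Psi\leq\frac C{1-s}+Cr^{-2s}\Sigma\qquad\textrm{in }B_{5r}(x).\]
Let $x'\in\overline B_r(x)$ be such that $W(x')=S_r(x)$.
Then $\Psi(x')\leq64\,\Sigma$.
Moreover, $\Psi(y)\geq S_r(y)-W(y)$ for $y\in B_r(x)\subset B_{2r}(x')$.
We apply Theorem \ref{thm-sup} in $B_{4r}(x')\subset B_{5r}(x)$, and use the subadditivity of $t\mapsto t^\sigma$.
With $\nu=2s_0\sigma$, this gives
\[\frac1{|B_r|}\int_{B_r(x)}(S_r-W)^\sigma\leq Cr^\nu+C\sum_{j\geq1}8^{-\nu j}\bigl(S_{8^jr}(x)-S_r(x)\bigr)^\sigma.\]

We now integrate over $x\in B_3$.
Since $S_r-W$ vanishes outside $B_2$, the left hand side becomes $D(r)$.
On the right hand side we use that for each $\kappa>0$ there is $C_\kappa$ such that
\[(b-a)^\sigma\leq\kappa a^\sigma+C_\kappa(b^\sigma-a^\sigma),\qquad0\leq a\leq b.\]
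(If $b\leq(1+\kappa^{1/\sigma})a$, the first term suffices. Otherwise $b^\sigma-a^\sigma\geq c_\kappa b^\sigma$.)
We take $a=S_r-W$ and $b=S_{8^jr}-W$.
For a small universal $\kappa$, the resulting term $C\kappa D(r)$ is absorbed by the left hand side, and we arrive at
\begin{equation}\label{D}
D(r)\leq C_2r^\nu+C_2\sum_{j\geq1}8^{-\nu j}\bigl(D(8^jr)-D(r)\bigr),\qquad r\leq1.
\end{equation}

\emph{Step 3: decay of $D$.}
Choose $0<\beta_0<\min\{\nu,1\}$ so small that $C_2\sum_{j\geq1}8^{-\nu j}(8^{\beta_0j}-1)\leq\frac12$, and let $C_3=2C_2+\sup D$.
We claim that $D(r)\leq C_3r^{\beta_0}$ for all $r=8^{-k}$, $k\in\mathbb Z$.

This is clear for $k\leq0$.
If it failed for the first time at some $k\geq1$, then $D(8^jr)-D(r)\leq C_3r^{\beta_0}(8^{\beta_0j}-1)$ for all $j\geq1$.
By \eqref{D} we would get
\[D(r)\leq C_2r^\nu+\tfrac12C_3r^{\beta_0}\leq C_3r^{\beta_0},\]
a contradiction.
By monotonicity, $D(r)\leq Cr^{\beta_0}$ for all $r>0$.

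To conclude, note that $W(\cdot+h)-W$ has integral zero.
Hence
\[\int_{\R^n}|W(\cdot+h)-W|=2\int_{\R^n}\bigl(W(\cdot+h)-W\bigr)^+\leq2\int_{B_3}\bigl(S_{|h|}-W\bigr)\leq CD(|h|)\leq C|h|^{\beta_0}.\]
Since $W=w$ in $B_{13/16}$ and $|h|\leq\frac1{16}$, this is the estimate we wanted.
\end{proof}

\end{document}
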